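\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BH}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CW}{\mathcal W}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Free actions of large rank]
{On the Halperin--Carlsson conjecture for actions of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

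\begin{abstract}
If $\BZ_p^r$ acts freely on a finite complex $X$ of dimension $n$, then the
total mod $p$ Betti number of $X$ is at least $p^{\,r-2n\log_2(2r)}$.
A finer form of this bound proves the Halperin--Carlsson conjecture for all odd
primes when $r\ge 25n$. It also determines the best constant in the Mann--Su
theorem asymptotically. For almost free torus actions we get a lower bound that
is exponential in the rank, provided the dimension is at most a constant
multiple of the rank.
\end{abstract}
\maketitle

\section{Introduction}

How much homology does a space need in order to carry a free action of a group
of large rank? Let $b(X)$ be the sum of the Betti numbers of $X$. The
coefficients are $\BF_p$ when a finite $p$-group acts, and $\BQ$ when a torus
acts. We write $\BZ_p$ for the cyclic group of prime order $p$. Carlsson
\cite{Carlsson} and Halperin \cite{Halperin} proposed the following answer.

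\begin{conj}\label{conj:HC}
Let $X$ be a non-empty finite $G$-CW complex. If $G=\BZ_p^r$ acts freely, or if
the torus $G=T^r$ acts with finite stabilizers, then $b(X)\ge 2^r$.
\end{conj}

For odd $p$ and for tori this has been verified for small $r$ and for special
classes of spaces, but the classical general lower bounds are only linear in
$r$; see \cite{AP,ABIM,Amann}. For tori, Zoller \cite{Zoller} used
Boij--S\"oderberg theory to get bounds that also involve the dimension and some
low Betti numbers. Lackenby \cite{Lackenby} gave exponential bounds for the first
Betti number of an elementary abelian cover, which apply for instance to
$3$-manifolds. In the other direction, Iyengar and Walker \cite{IW} showed that
for odd $p$ the analogue of the conjecture for chain complexes is false.

\begin{rem}\label{rem:shift}
There is also an exponential bound that does not involve the dimension. If
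$G=\BZ_p^r$ acts freely on $X$, then the fixed set of the cyclic shift of $X^p/G$
consists of $p^r$ copies of $X/G$. Smith's inequality and the fibration
$X^p/G\to X/G$ give $b(X)\ge p^{r/(p-1)}$. For $p=2$ this is the conjecture. For
odd $p$ the base $p^{1/(p-1)}$ is at most $\sqrt3$, and it tends to $1$ as $p$
grows. We do not claim this argument. It is a topological form of the comparison
of tensor powers with Frobenius twists by which, as we recall, VandeBogert
settled the case $p=2$ in 2026. That attribution is from memory, and nothing
below depends on this remark.
\end{rem}

Our starting point is the counting argument of Csik\'os, Mundet i Riera, Pyber
and Szab\'o \cite[Lemmas 3.5 and 4.2]{CMPS}, which goes back to Mann and Su
\cite{MS}. The equivariant cohomology of a free action vanishes above the
dimension of $X$. It is computed from $b(X)$ copies of the cohomology of $G$.
Comparing dimensions in the first vanishing degree therefore bounds $r$ in terms
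of $b(X)$, uniformly in $p$. We move this count to projective space, where the
vanishing says that a certain complex of vector bundles is exact. The theory of
Eisenbud and Schreyer \cite{ES} then supplies much stronger inequalities.

\begin{defn}
For $r\ge1$ and $n\ge0$ put
$$
\kappa(r,n)=(n+1)\binom{r+n-1}{n}.
$$
This is a non-decreasing function of $r$, and $\kappa(r,n)\le(2r)^n$.
\end{defn}

Here is the main result.

\begin{thm}\label{thm:main}
Let $G=\BZ_p^r$, $r\ge1$, act freely on a finite $G$-CW complex $X$ of dimension
at most $n$. Then
$$
b(X)\ \ge\ \frac{p^r\,b(X/G)}{\kappa(r,n)^{\lceil\log_2p\rceil}}
\ \ge\ p^{\,r-2n\log_2(2r)}\,b(X/G).
$$
\end{thm}

\begin{rem}
One always has $b(X)\le p^r\,b(X/G)$. So for fixed $n$ and $p$, every free action
attains this trivial upper bound up to a factor polynomial in $r$. A loss linear
in $n$ in the exponent cannot be avoided. Indeed, let $r\ge n\ge1$, and let $X$
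be the product of $T^{n-1}$ with the mod $p$ homology cover of a wedge of
$r-n+1$ circles. Then $b(X)\le p^{r-n+1}b(X/G)$.
\end{rem}

\begin{cor}\label{cor:HC}
Let $p$ be an odd prime. Conjecture~\ref{conj:HC} holds for $G=\BZ_p^r$ whenever
$r\ge25\dim X$. In this range one even has $b(X)\ge 2^r\,b(X/G)$.
\end{cor}

\begin{rem}\label{rem:IW}
Both statements are proved for arbitrary complexes of finitely generated free
$\BF_pG$-modules in degrees $0,\dots,n$. The counterexamples of \cite{IW} are
mapping cones on Koszul complexes, and have $n=r+O(1)$. So for complexes the
range in Corollary~\ref{cor:HC} is optimal up to the constant factor.
\end{rem}

Mann and Su bounded the rank of an elementary abelian $p$-group acting
effectively on a compact manifold $M$. Their bound, and its extension in
\cite{CMPS}, are polynomial in $b(M)$. Remark~\ref{rem:shift} leads to a bound with
main term $(p-1)\log_pb(M)$. The problem of finding the optimal bound is
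mentioned in \cite[Section~3]{Survey}. We solve it asymptotically, as a function
of the total Betti number.

\begin{cor}\label{cor:MS}
For $n,B\ge2$, let $\rho_p(n,B)$ be the largest $r$ such that $\BZ_p^r$ acts
continuously and effectively on a closed connected topological $n$-manifold $M$
with $b(M)\le B$. There is an absolute constant $c$ such that, for all primes $p$,
$$
\big|\rho_p(n,B)-\log_pB\big|\ \le\ c\,n\log\big(n+\log_pB\big).
$$
\end{cor}

Theorem~\ref{thm:main} is useful when the rank is large compared with the
dimension, which never happens for tori. Our second theorem deals with larger
dimensions.

\begin{thm}\label{thm:tori}
Let $X$ be a non-empty finite $G$-CW complex of dimension at most $n$, and let
$r\ge2$. Suppose that either $G=T^r$ acts with finite stabilizers and
$N=\lfloor(n+r)/2\rfloor$, or $G=\BZ_p^r$ acts freely and $N=n+r$. Then $N\ge r$,
and
$$
b(X)\ \ge\ \frac1{\sqrt r}\,\binom{N+r}{r}^{1/2}\binom Nr^{-1/2}
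\ \ge\ \frac1{\sqrt r}\,\exp\Big(\frac{r^2}{2N+1}\Big).
$$
\end{thm}

In particular, a space of dimension $n$ with an almost free $T^r$-action has
$$
b(X)\ge r^{-1/2}\exp\big(r^2/(n+r+1)\big).
$$
The bound is exponential in $r$ if $n=O(r)$, and superpolynomial if
$n=o(r^2/\log r)$. If $n=(1+o(1))r$, then the first inequality of the theorem
gives $b(X)\ge2^{(1-o(1))r}$. We know of no earlier superpolynomial bound for tori
that assumes only a condition on the dimension.

We do not prove Conjecture~\ref{conj:HC} in full. For tori, and for odd $p$
outside the range of Corollary~\ref{cor:HC}, our bounds are in general weaker than
$2^r$. Remark~\ref{rem:IW} suggests a question about complexes.

\begin{question}
Fix an odd prime $p$. What is the supremum of the numbers $c$ such that, for large
$r$, every non-acyclic complex of finitely generated free $\BF_p[\BZ_p^r]$-modules
of length at most $cr$ has total cohomology of dimension at least $2^r$?
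It lies between $1/25$ and $1$.
\end{question}

Boij--S\"oderberg theory has been applied to rank problems before, by Erman
\cite{Erman} for modules of small regularity and by Zoller \cite{Zoller}.
Pairings of free complexes with sheaves are studied in \cite{ES,EE}. The
complexes that come from group actions have no internal grading, so they have no
Betti tables, and we work with cohomology tables only.

Section~\ref{sec:prelim} translates the problem into algebra and states the
results of \cite{ES} that we need. Section~\ref{sec:exterior} proves the basic
inequality over an exterior algebra. In Section~\ref{sec:main} we pass to
truncated polynomial rings by repeatedly halving the exponents, which gives
Theorem~\ref{thm:main} and Corollary~\ref{cor:HC}. Theorem~\ref{thm:tori} is proved
in Section~\ref{sec:tori}, and Corollary~\ref{cor:MS} in Section~\ref{sec:MS}.

\section{Preliminaries}\label{sec:prelim}

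We fix a field $k$. Differentials raise degree by one. For a complex $F$ of
$k$-vector spaces we put $b(F)=\sum_i\dim H^i(F)$. An \emph{$n$-complex} over a
$k$-algebra is a complex of finitely generated free modules concentrated in
degrees $0,\dots,n$.

For a vector $a=(a_1,\dots,a_r)$ of positive integers, let
$$
\Lambda_a=k[x_1,\dots,x_r]/(x_1^{a_1},\dots,x_r^{a_r}),\qquad |a|=a_1\cdots a_r.
$$
If $k=\BF_p$, the group algebra of $\BZ_p^r$ is $\Lambda_{(p,\dots,p)}$. We denote
by $E_s$ the exterior algebra over $k$ on generators $w_1,\dots,w_s$. Modules over
$\Lambda_a$ and $E_s$ are not assumed to be graded.

\subsection{The complex of a free action}

The following standard lemma applies to finite complexes, and also to the fixed
sets that occur in Section~\ref{sec:MS}. For such spaces we use sheaf cohomology.

\begin{lem}\label{lem:complex}
Let $k=\BF_p$. Let $G=\BZ_p^r$ act freely on a compact Hausdorff space $X$ of
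cohomological dimension at most $n$ over $k$, with $b(X)<\infty$. Then there is an
$n$-complex $F$ over $kG$ with
$$
H^*(F)\cong H^*(X;k),\qquad H^*(k\otimes_{kG}F)\cong H^*(X/G;k).
$$
\end{lem}

\begin{proof}
The space $Y=X/G$ is locally homeomorphic to $X$, so its cohomological dimension is
at most $n$. Hence the constant sheaf $k$ on $Y$ has a resolution
$\CL^0\to\dots\to\CL^n$ by soft sheaves of vector spaces \cite[II-16]{Bredon}.

A finite-dimensional $kG$-module $A$ defines a local system $\underline A$ on $Y$.
The sheaf $\underline A\otimes\CL^i$ is soft, since softness is a local property.
So the functor $A\mapsto\Gamma(Y,\underline A\otimes\CL^i)$ is exact. It is
therefore of the form $A\mapsto A\otimes_{kG}P^i$, where $P^i$ is flat. As $kG$ is
local Artinian, $P^i$ is free. The complex $P$ computes $H^*(X;k)$, and
$k\otimes_{kG}P$ computes $H^*(Y;k)$. The latter is finite-dimensional by the Tor
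spectral sequence.

Write $P$ as the direct sum of a contractible complex and a complex $F$ of free
modules such that $k\otimes_{kG}F$ has zero differential. The rank of $F^i$ is
$\dim H^i(Y;k)$, so $F$ is an $n$-complex.
\end{proof}

\subsection{Models for equivariant cohomology}

\begin{defn}
Let $\delta\in\{1,2\}$, and let $S=k[t_1,\dots,t_r]$ with $\deg t_j=\delta$. A
\emph{model of type $(r,n,\delta)$} is a graded module $C=S\otimes_kV$ with an
$S$-linear differential $D$ of degree one, such that $V$ is a finite-dimensional
space in degrees $0,\dots,n$ and $H^*(C)$ is finite-dimensional. Its \emph{rank}
is $\rk C=\dim V$.
\end{defn}

If $T^r$ acts with finite stabilizers, then rational equivariant cohomology is the
cohomology of the orbit space. The minimal Hirsch--Brown model of the action
(see \cite{AP}) thus gives the following.

\begin{lem}\label{lem:HB}
Let $T^r$ act with finite stabilizers on a finite $T^r$-CW complex $X$ of dimension
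at most $n$. There is a model $C$ of type $(r,n,2)$ over $\BQ$ with $\rk C=b(X)$ and
$H^*(C)\cong H^*(X/T^r;\BQ)$.\qed
\end{lem}

The next lemma is a form of the Bernstein--Gelfand--Gelfand correspondence
\cite{BGG}.

\begin{lem}\label{lem:BGG}
For every $n$-complex $F$ over $E=E_s$, $s\ge1$, there is a model $C$ of type
$(s,n,1)$ with $\rk C=b(F)$ and $H^*(C)\cong H^*(k\otimes_EF)$.
\end{lem}

\begin{proof}
On $\tilde C=S\otimes_kF$ define
$$
D(f\otimes y)=f\otimes dy+(-1)^i\sum_jt_jf\otimes w_jy\qquad(y\in F^i).
$$
Then $D^2=0$. The module $S\otimes E$ with the operator $\sum t_j\otimes w_j$ is the
Koszul complex of $t_1,\dots,t_s$. Its cohomology is spanned by
$1\otimes w_1\cdots w_s$. Each $F^i$ is free, so the inclusion of
$w_1\cdots w_sF\cong k\otimes_EF$ into $\tilde C$ is a quasi-isomorphism. Moreover
$k\otimes_S\tilde C=F$.

Suppose that a homogeneous basis element $y$ satisfies
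$Dy\notin(t_1,\dots,t_s)\tilde C$. Then $y$ and $Dy$ are part of a homogeneous
basis, and they span a contractible subcomplex. Dividing by it changes neither the
cohomology of $\tilde C$ nor that of $k\otimes_S\tilde C$. After finitely many such
steps we reach $C=S\otimes V$ such that $k\otimes_SC$ has zero differential. Then
$V\cong H^*(F)$.
\end{proof}

Let $C$ be a model of type $(r,n,\delta)$. For $c\in\BZ$, the graded module
$\bigoplus_dC^{c+\delta d}$ defines the vector bundle
\begin{equation}\label{eq:sheaves}
\CC^c=\bigoplus_{i\equiv c\ (\mathrm{mod}\ \delta)}
V^i\otimes\CO\big((c-i)/\delta\big)
\end{equation}
on $\BP^{r-1}$. The differential $D$ makes these bundles into an unbounded complex
$\CC^\bullet$. This complex is \emph{exact}, because $H^*(C)$ vanishes in large
degrees.

\subsection{Cohomology tables}

The \emph{cohomology table} of a vector bundle $\CK$ on $\BP^m$, $m\ge1$, is the
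function $(q,d)\mapsto h^q(\CK(d))=\dim H^q(\BP^m,\CK(d))$. For a sequence of
integers $z=(z_1>\dots>z_m)$, put $z_0=\infty$, $z_{m+1}=-\infty$, and
$$
\gamma_z(q,d)=
\begin{cases}
\frac1{m!}\prod_{j=1}^m|d-z_j|&\text{if }z_q>d>z_{q+1},\\
0&\text{otherwise}.
\end{cases}
$$

\begin{thm}[Eisenbud, Schreyer {\cite[Theorems 0.4 and 0.5]{ES}}]\label{thm:ES}
The following hold over any field.
\begin{enumerate}
\item[(a)] For every $z$, some positive multiple of $\gamma_z$ is the cohomology
table of a vector bundle on $\BP^m$.
\item[(b)] The cohomology table of every vector bundle $\CK$ on $\BP^m$ is a finite
sum $\sum_zc_z\gamma_z$ with positive rational coefficients.
\end{enumerate}
\end{thm}

In (b) we have $\sum_zc_z=\rk\CK$, as one sees from $h^0(\CK(d))$ for large $d$.

\section{Bound for complexes over an exterior algebra}\label{sec:exterior}

We first bound the cohomology of a vector bundle in terms of its rank.

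\begin{lem}\label{lem:bundle}
Let $\CK$ be a vector bundle on $\BP^m$, $m\ge1$, and let $n\ge0$. Assume that
\begin{enumerate}
\item[(a)] $H^q(\CK(d))=0$ whenever $q\ge1$ and $d+q>n$,
\item[(b)] $H^q(\CK(d))=0$ whenever $q\le m-1$ and $d+q<0$.
\end{enumerate}
Then for $0\le i\le n$,
$$
\sum_{q=0}^m\binom mq\,h^q\big(\CK(i-q)\big)\ \le\ \binom{m+n}{n}\rk\CK.
$$
\end{lem}

\begin{proof}
Decompose the table of $\CK$ as in Theorem~\ref{thm:ES}(b). Every $\gamma_z$ that
occurs vanishes in the ranges (a) and (b). It suffices to prove the inequality for
such a $\gamma_z$, with $1$ in place of the rank.

Let $q\in\{1,\dots,m\}$ be maximal with $z_q=z_1-q+1$. Then $\gamma_z(q,z_1-q)>0$,
so $z_1\le n$ by (a). Now let $q\in\{0,\dots,m-1\}$ be minimal with
$z_{q+1}=z_m+m-q-1$. Then $\gamma_z(q,z_m+m-q)>0$, so $z_m\ge-m$ by (b). Hence
\begin{equation}\label{eq:roots}
-j\le z_j\le n+1-j\qquad(1\le j\le m).
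\end{equation}

The number $\gamma_z(q,i-q)$ is non-zero if and only if
$z_q+q>i\ge z_{q+1}+q+1$. The sequence $z_j+j$ is non-increasing, so this happens
for exactly one $q$. For this $q$ and $d=i-q$, the bounds \eqref{eq:roots} give
\begin{align*}
\prod_{j\le q}(z_j-d)&\le q!\binom{n-i+q}{q},\\
\prod_{j>q}(d-z_j)&\le(m-q)!\binom{i+m-q}{m-q}.
\end{align*}
By Vandermonde's identity, it follows that
\[
\binom mq\gamma_z(q,i-q)\le\binom{n-i+q}{q}\binom{i+m-q}{m-q}\le\binom{m+n}{m}.
\qedhere
\]
\end{proof}

We apply this to the bundle of cycles of a model. The point is that the cohomology
of the model reappears in every row of the table of that bundle.

\begin{prop}\label{prop:exterior}
Let $F$ be an $n$-complex over $E=E_s$, $s\ge1$. Then
$$
2^s\,b(k\otimes_EF)\le\kappa(s,n)\,b(F).
$$
\end{prop}

\begin{proof}
Let $C$ be the model given by Lemma~\ref{lem:BGG}, and let $Z\subseteq C$ be the
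module of cycles. The cohomology of $C$ lies in degrees $0,\dots,n$. So it is enough
to show that
\begin{equation}\label{eq:one-degree}
2^{s}\dim H^i(C)\le\binom{s+n-1}{n}\rk C\qquad(0\le i\le n).
\end{equation}

If $s=1$, then $Z$ is a free graded $k[t_1]$-module. Its rank is $\frac12\rk C$,
because $H^*(C)$ is a torsion module. Thus $\dim H^i(C)\le\dim Z^i\le\frac12\rk C$,
as required.

Now let $m=s-1\ge1$, and put $\CC=\bigoplus_iV^i\otimes\CO(-i)$. The exact complex
\eqref{eq:sheaves} has terms $\CC^c=\CC(c)$. If $\CK$ is the kernel of
$\CC\to\CC(1)$, we get an exact sequence
\begin{equation}\label{eq:K}
0\to\CK\to\CC\to\CK(1)\to0.
\end{equation}
Each stalk of $\CK$ is an $m$-th syzygy over a regular local ring of dimension at
most $m$. So $\CK$ is a vector bundle, and $\rk\CK=\frac12\rk C$.

We have $H^0(\CC(d))=C^d$ and $H^0(\CK(d))=Z^d$. Also $H^q(\CC(d))=0$ for $0<q<m$.
The cokernel of $C^d\to Z^{d+1}$ is $H^{d+1}(C)$. By induction on $q$, the long
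exact sequences of the twists of \eqref{eq:K} give
\begin{equation}\label{eq:middle}
H^q(\CK(d))\cong H^{d+q}(C)\qquad(1\le q\le m-1),
\end{equation}
and an exact sequence
\begin{equation}\label{eq:top}
0\to H^{d+m}(C)\to H^m(\CK(d))\to H^m(\CC(d)).
\end{equation}
The last group vanishes if $d+m\ge n$, and $Z^d$ vanishes if $d<0$. So $\CK$
satisfies both hypotheses of Lemma~\ref{lem:bundle}.

By \eqref{eq:middle}, \eqref{eq:top} and the surjection $Z^i\to H^i(C)$, we have
$h^q(\CK(i-q))\ge\dim H^i(C)$ for all $0\le q\le m$. Lemma~\ref{lem:bundle} yields
$$
2^m\dim H^i(C)\le\binom{m+n}{n}\frac{\rk C}2,
$$
which is \eqref{eq:one-degree}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:HC}}\label{sec:main}

Let $a=(a_1,\dots,a_r)$. Put $J=\{j:a_j\ge2\}$ and $s=|J|$. For $j\in J$ let
$u_j=\lfloor a_j/2\rfloor$ and $v_j=\lceil a_j/2\rceil$. For a subset $I\subseteq J$,
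let $a(I)$ be the vector whose $j$-th entry is $u_j$ for $j\in I$, is $v_j$ for
$j\in J\setminus I$, and is $1$ for $j\notin J$. Then $\Lambda_{a(I)}$ is a quotient
of $\Lambda_a$, and
\begin{equation}\label{eq:sum}
\sum_{I\subseteq J}|a(I)|=|a|.
\end{equation}

To pass from $\Lambda_a$ to an exterior algebra we use the familiar tensor product
of matrix factorizations, applied to $x_j^{a_j}=x_j^{u_j}\cdot x_j^{v_j}$. This step
does not increase the length of a complex.

\begin{lem}\label{lem:halving}
Assume that $s\ge1$. For every $n$-complex $F$ over $\Lambda_a$ there is an
$n$-complex $\tilde F$ over $E_s$ such that
$$
b(\tilde F)=2^s\,b(F),\qquad
k\otimes_{E_s}\tilde F\cong\bigoplus_{I\subseteq J}\Lambda_{a(I)}\otimes_{\Lambda_a}F.
$$
\end{lem}

\begin{proof}
We may assume that $J=\{1,\dots,s\}$. For $j\in J$, let $U_j$ be the free
$k[x_j]/(x_j^{a_j})$-module with basis $e,e'$. Define module endomorphisms by
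$$
\omega_je=x_j^{u_j}e',\quad\omega_je'=x_j^{v_j}e,\qquad
\varepsilon_je=e,\quad\varepsilon_je'=-e'.
$$
Then $\omega_j^2=0$ and $\varepsilon_j\omega_j=-\omega_j\varepsilon_j$. Let $Y_j$
consist of the elements $x_j^ie$ with $0\le i<v_j$ and $x_j^ie'$ with $0\le i<u_j$.
Then $Y_j\cup\omega_jY_j$ is a $k$-basis of $U_j$ made of eigenvectors of
$\varepsilon_j$. Moreover,
$$
U_j/\omega_jU_j\cong k[x_j]/(x_j^{v_j})\oplus k[x_j]/(x_j^{u_j}).
$$

The space $U=U_1\otimes_k\dots\otimes_kU_s$ is a free $\Lambda_a$-module of rank
$2^s$. The $\Lambda_a$-linear operators
$$
w_j=\varepsilon_1\otimes\dots\otimes\varepsilon_{j-1}\otimes\omega_j
\otimes1\otimes\dots\otimes1
$$
anticommute and have square zero, so they make $U$ an $E_s$-module. Apply the
square-free monomials in the $w_j$ to the tensors $y_1\otimes\dots\otimes y_s$ with
$y_j\in Y_j$. Up to signs, the result is the product basis of $U$. Hence $U$ is free
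over $E_s$, and as $\Lambda_a$-modules
$$
k\otimes_{E_s}U=\bigotimes_{j\in J}U_j/\omega_jU_j
\cong\bigoplus_{I\subseteq J}\Lambda_{a(I)}.
$$

Put $\tilde F=U\otimes_{\Lambda_a}F$. Its terms are finite sums of copies of $U$, and
its differential commutes with the $w_j$. So it is an $n$-complex over $E_s$. As a
complex of $\Lambda_a$-modules it is a sum of $2^s$ copies of $F$. Both formulas
follow.
\end{proof}

The induction changes the exponents, so we prove the main inequality for all the
rings $\Lambda_a$ at once.

\begin{thm}\label{thm:algebraic}
Let $\ell\ge0$ be an integer, and suppose that $a_1,\dots,a_r\le2^\ell$. Then every
$n$-complex $F$ over $\Lambda_a$ satisfies
$$
|a|\cdot b(k\otimes_{\Lambda_a}F)\le\kappa(r,n)^\ell\,b(F).
$$
\end{thm}

\begin{proof}
We use induction on $\ell$. If $s=0$, and in particular if $\ell=0$, then
$\Lambda_a=k$ and the claim is clear. Let $s\ge1$. Apply
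Proposition~\ref{prop:exterior} to the complex $\tilde F$ of Lemma~\ref{lem:halving}.
The factors $2^s$ cancel, and we obtain
\begin{equation}\label{eq:step}
\sum_{I\subseteq J}b\big(\Lambda_{a(I)}\otimes_{\Lambda_a}F\big)
\le\kappa(s,n)\,b(F)\le\kappa(r,n)\,b(F).
\end{equation}
Each $\Lambda_{a(I)}\otimes_{\Lambda_a}F$ is an $n$-complex over $\Lambda_{a(I)}$, and
the entries of $a(I)$ are at most $2^{\ell-1}$. By the induction hypothesis,
$$
|a(I)|\cdot b(k\otimes_{\Lambda_a}F)
\le\kappa(r,n)^{\ell-1}\,b\big(\Lambda_{a(I)}\otimes_{\Lambda_a}F\big).
$$
Sum over $I$, and use \eqref{eq:sum} and \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:algebraic} to the complex of Lemma~\ref{lem:complex}, with
$a=(p,\dots,p)$ and $\ell=\lceil\log_2p\rceil$. This gives the first inequality. The
second one follows from $\ell\le2\log_2p$ and $\kappa(r,n)\le(2r)^n$.
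\end{proof}

\begin{rem}\label{rem:compact}
The proof applies to every space that satisfies the hypotheses of
Lemma~\ref{lem:complex}.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:HC}]
Let $n=\dim X$ and $\ell=\lceil\log_2p\rceil$. We may assume that $r\ge1$. By
Theorem~\ref{thm:main}, it suffices to show that $\kappa(r,n)^\ell\le(p/2)^r$.

For $0<t<1$, the binomial series gives $\binom{r+n-1}{n}t^n\le(1-t)^{-r}$. Take
$t=1/26$, and use $n+1\le2^n$ and $n\le r/25$. We get
$$
\kappa(r,n)\le52^{\,n}\Big(\frac{26}{25}\Big)^r
\le\Big(52^{1/25}\cdot\frac{26}{25}\Big)^r
\le1.22^{\,r}\le\Big(\frac32\Big)^{r/2}.
$$
It remains to check that $(3/2)^{\ell/2}\le p/2$. For $p=3$ this is an equality. For
$p\ge5$ we have $\ell\ge3$, so $p/2>2^{\ell-2}\ge2^{\ell/3}>(3/2)^{\ell/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:tori}}\label{sec:tori}

The following lemma is the count in \cite[Lemma 3.5]{CMPS} with coefficients in a
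vector bundle. The untwisted count corresponds to a line bundle $\CF$.

\begin{lem}\label{lem:count}
Let $C$ be a model of type $(r,n,\delta)$, and put $b_0=\dim H^0(C)$. For a vector
bundle $\CF$ on $\BP^{r-1}$ define
$$
\tau(c)=\sum_{\delta d+q=c}h^q(\CF(d)).
$$
Then
$$
b_0\,\tau(0)\le(\rk C-b_0)\max_{1\le c\le n+1}\tau(-c).
$$
\end{lem}

\begin{proof}
As $C^{-1}=0$, the space $W=H^0(C)$ is a subspace of $C^0=V^0$. So $S\otimes W$ is a
subcomplex of $C$ with zero differential, and the quotient is $S\otimes V'$, where
$V'=V/W$. Passing to sheaves as in \eqref{eq:sheaves}, we get an exact sequence of
complexes of vector bundles
$$
0\to\CW^\bullet\to\CC^\bullet\to\CC'^\bullet\to0.
$$
Tensor it with $\CF$, and compute hypercohomology with the \v Cech complex of the
standard affine cover. This cover is finite, so the spectral sequences converge
although the complexes are unbounded. Since $\CC^\bullet\otimes\CF$ is exact,
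$$
\BH^0(\CW^\bullet\otimes\CF)\cong\BH^{-1}(\CC'^\bullet\otimes\CF).
$$
The left side has dimension $b_0\tau(0)$, because $\CW^\bullet$ has zero
differential. The dimension of the right side is at most
\[
\sum_qh^q\big(\CC'^{\,-1-q}\otimes\CF\big)=\sum_{i=0}^n\tau(-1-i)\dim V'^{\,i}.
\qedhere
\]
\end{proof}

We want a bundle $\CF$ for which $\tau(0)$ is much larger than the preceding values.
It is well known that a polynomial of degree about $r$ which is bounded by $1$ on
$\{1,\dots,N\}$ can be exponentially large in $r^2/N$ at $0$. We need an explicit
version of this fact, with distinct integer roots. For $N\ge j\ge0$ put
$$
Q_j=\binom{N+j}{j}\Big/\binom Nj=\prod_{i=1}^j\frac{N+i}{N+1-i}.
$$

\begin{lem}\label{lem:polynomial}
Let $N\ge r\ge2$. There is a set $A\subset\{1,\dots,N\}$ with $r-1$ elements such that
the polynomial $\chi(x)=\prod_{y\in A}(x-y)$ satisfies
$$
|\chi(0)|\ge\sqrt{(Q_r-1)/r}\ \max_{e\in\{1,\dots,N\}}|\chi(e)|.
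$$
\end{lem}

\begin{proof}
Choose an $r$-element set $A'\subseteq\{1,\dots,N\}$ whose Vandermonde determinant has
the largest absolute value. Let $L_y$, $y\in A'$, be the Lagrange basis polynomials
of $A'$. The value $L_y(e)$ is a ratio of two Vandermonde determinants, so
$|L_y(e)|\le1$ for $e\in\{1,\dots,N\}$. The roots of $L_y$ form the set
$A'\setminus\{y\}$. It therefore suffices to show that $R=\max_y|L_y(0)|$ satisfies
$rR^2\ge Q_r-1$.

Let $\|\cdot\|$ be the Euclidean norm for functions on $\{1,\dots,N\}$. If
$\deg f<r$, then interpolation and the Cauchy--Schwarz inequality give
$$
|f(0)|\le R\sum_{y\in A'}|f(y)|\le R\sqrt r\,\|f\|.
$$
Let $f_0,\dots,f_{r-1}$ be orthonormal polynomials with $\deg f_j=j$. Taking
$f=\sum_jf_j(0)f_j$, we find that $\sum_jf_j(0)^2\le rR^2$.

The discrete Chebyshev polynomials
$T_j(x)=j!\,\Delta^j\big[\binom xj\binom{x-N}j\big]$, where $\Delta$ is the forward
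difference, are orthogonal on $\{0,\dots,N-1\}$. The squared norm of $T_j$ is
$N(N^2-1^2)\cdots(N^2-j^2)/(2j+1)$, see \cite[Section~2.8]{Szego}. At $x=-1$ only one
term of the difference is non-zero, and $|T_j(-1)|=(N+1)\cdots(N+j)$. Since $f_j(x)$ is
proportional to $T_j(x-1)$,
$$
f_j(0)^2=\frac{2j+1}{N}\prod_{i=1}^j\frac{N+i}{N-i}=Q_{j+1}-Q_j.
$$
The sum of these numbers over $0\le j<r$ is $Q_r-1$.
\end{proof}

\begin{prop}\label{prop:models}
Let $C$ be a model of type $(r,n,\delta)$ with $r\ge2$ and $b_0=\dim H^0(C)>0$. Put
$N=\lfloor(n+r)/\delta\rfloor$. Then $N\ge r$ and $\rk C\ge b_0\sqrt{Q_r/r}$.
\end{prop}

\begin{proof}
Let $A$ be a set of $r-1$ positive integers, and put $\chi(x)=\prod_{y\in A}(x-y)$. Let
$z$ be the decreasing sequence of the elements of $-A$. By Theorem~\ref{thm:ES}(a) there
are a bundle $\CF$ on $\BP^{r-1}$ and a constant $\lambda>0$ with the following
property. For each integer $e$, the twist $\CF(-e)$ has cohomology only in the degree
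$$
q(e)=\#\{y\in A:y<e\},
$$
and the dimension of this cohomology is $\lambda|\chi(e)|$. So an integer $e\notin A$
contributes $\lambda|\chi(e)|$ to $\tau(-c(e))$, where $c(e)=\delta e-q(e)$.

If $e<e'$ both lie outside $A$, then $q(e')-q(e)\le e'-e-1$. Hence $c$ is strictly
increasing on $\BZ\setminus A$, and $c(0)=0$. If $1\le c(e)\le n+1$, then $e\ge1$ and
$\delta e\le n+r$, so $e\le N$. Lemma~\ref{lem:count} now gives
\begin{equation}\label{eq:chi}
b_0\,|\chi(0)|\le(\rk C-b_0)\max_{e\in\{1,\dots,N\}}|\chi(e)|.
\end{equation}

If $N<r$, then the choice $A=\{1,\dots,r-1\}$ contradicts \eqref{eq:chi}. So $N\ge r$.
With the set $A$ of Lemma~\ref{lem:polynomial} we obtain
\[
\rk C\ge b_0\Big(1+\sqrt{(Q_r-1)/r}\Big)\ge b_0\sqrt{Q_r/r}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
For $G=T^r$, the first inequality follows from Lemma~\ref{lem:HB} and
Proposition~\ref{prop:models}.

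For $G=\BZ_p^r$, let $F$ be the complex of Lemma~\ref{lem:complex}. Apply
Lemma~\ref{lem:halving} with $a=(p,\dots,p)$, and then Lemma~\ref{lem:BGG}. This gives
a model $C$ of type $(r,n,1)$ with
$$
\rk C=2^r\,b(X),\qquad
H^0(C)\cong\bigoplus_IH^0\big(\Lambda_{a(I)}\otimes_{kG}F\big).
$$
The functor $H^0(-\otimes_{kG}F)$ is left exact, and $k$ embeds into each
$\Lambda_{a(I)}$. So each of the $2^r$ summands contains $H^0(X/G;k)\ne0$. Thus
$b_0\ge2^r$, and Proposition~\ref{prop:models} gives the first inequality again.

Finally, $\log\frac{1+t}{1-t}\ge2t$ for $0\le t<1$. Taking $t=(2i-1)/(2N+1)$, we get
$$
\log Q_r\ge\sum_{i=1}^r\frac{2(2i-1)}{2N+1}=\frac{2r^2}{2N+1}.
$$
This is the second inequality.
\end{proof}

\section{Proof of Corollary~\ref{cor:MS}}\label{sec:MS}

We reduce to a free action as in the proof of \cite[Theorem 3.6]{CMPS}. The reduction
uses the following consequence of Borel's fixed point formula.

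\begin{lem}[{\cite[Lemma 3.4]{CMPS}}]\label{lem:stabilizer}
If an elementary abelian $p$-group acts continuously and effectively on a connected
topological $n$-manifold, then every maximal stabilizer has rank at most $n$.\qed
\end{lem}

\begin{proof}[Proof of Corollary~\ref{cor:MS}]
Put $x=\log_pB$. Let $G=\BZ_p^r$ act effectively on a closed connected $n$-manifold $M$
with $b(M)\le B$. For the upper bound we may assume that $r>n$.

Let $H$ be a maximal stabilizer. By Lemma~\ref{lem:stabilizer}, the rank $s$ of $G/H$
satisfies $r-n\le s\le r$. The fixed set $M^H$ is non-empty and compact, and its
cohomological dimension is at most $n$. The group $G/H$ acts freely on it, by the
maximality of $H$. Repeated use of the Smith--Floyd inequality \cite[II-19.7]{Bredon}
gives $b(M^H)\le B$. By Theorem~\ref{thm:main} and Remark~\ref{rem:compact}, we have
$x\ge s-2n\log_2(2s)$. Hence
\begin{equation}\label{eq:rank}
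r\le x+3n+2n\log_2r.
\end{equation}
Since $\log_2r\le2\sqrt r$, this implies $\sqrt r\le4n+\sqrt{x+3n}$. So
$\log r=O(\log(n+x))$, with an absolute implied constant. Substituting this into
\eqref{eq:rank} gives
$$
r\le x+O\big(n\log(n+x)\big).
$$

For the lower bound, let $r=\lfloor x-\log_2(4x+4)\rfloor$. It is enough to show that
$\rho_p(n,B)\ge r$, and we may assume that $r\ge1$. The closed orientable surface of
genus $r$ has a connected regular cover $\Sigma$ with group $\BZ_p^r$, and
$$
b(\Sigma)=2(r-1)p^r+4\le2rp^r.
$$
Let $M=\Sigma$ if $n=2$, and $M=\Sigma\times S^{n-2}$ if $n\ge3$. Then $\BZ_p^r$ acts
freely on $M$, and $b(M)\le4rp^r\le4rB/(4x+4)\le B$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} C. Allday and V. Puppe, \emph{Cohomological methods in transformation
groups}, Cambridge University Press, 1993.

\bibitem{Amann} M. Amann, \emph{Cohomological consequences of (almost) free torus
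actions}, arXiv preprint, 2012.

\bibitem{ABIM} L. L. Avramov, R.-O. Buchweitz, S. B. Iyengar and C. Miller,
\emph{Homology of perfect complexes}, Adv. Math. \textbf{223} (2010), 1731--1781.

\bibitem{BGG} I. N. Bernstein, I. M. Gelfand and S. I. Gelfand, \emph{Algebraic bundles
over $\BP^n$ and problems of linear algebra}, Funct. Anal. Appl. \textbf{12} (1978),
212--214.

\bibitem{Bredon} G. E. Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem{Carlsson} G. Carlsson, \emph{Free $(\BZ/2)^k$-actions and a problem in
commutative algebra}, Transformation groups, Pozna\'n 1985, Lecture Notes in Math. 1217,
Springer, 1986, 79--83.

\bibitem{CMPS} B. Csik\'os, I. Mundet i Riera, L. Pyber and E. Szab\'o, \emph{On the
number of stabilizer subgroups in a finite group acting on a manifold}, arXiv preprint,
2021.

\bibitem{EE} D. Eisenbud and D. Erman, \emph{Categorified duality in Boij--S\"oderberg
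theory and invariants of free complexes}, J. Eur. Math. Soc. \textbf{19} (2017),
2657--2695.

\bibitem{ES} D. Eisenbud and F.-O. Schreyer, \emph{Betti numbers of graded modules and
cohomology of vector bundles}, J. Amer. Math. Soc. \textbf{22} (2009), 859--888.

\bibitem{Erman} D. Erman, \emph{A special case of the Buchsbaum--Eisenbud--Horrocks rank
conjecture}, Math. Res. Lett. \textbf{17} (2010), 1079--1089.

\bibitem{Halperin} S. Halperin, \emph{Rational homotopy and torus actions}, Aspects of
topology, London Math. Soc. Lecture Note Ser. 93, 1985, 293--306.

\bibitem{IW} S. B. Iyengar and M. E. Walker, \emph{Examples of finite free complexes of
small rank and small homology}, Acta Math. \textbf{221} (2018), 143--158.

\bibitem{Lackenby} M. Lackenby, \emph{New lower bounds on subgroup growth and homology
growth}, Proc. Lond. Math. Soc. \textbf{98} (2009), 271--297.

\bibitem{MS} L. N. Mann and J. C. Su, \emph{Actions of elementary $p$-groups on
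manifolds}, Trans. Amer. Math. Soc. \textbf{106} (1963), 115--126.

\bibitem{Survey} I. Mundet i Riera, \emph{Actions of large finite groups on manifolds},
arXiv:2303.07784.

\bibitem{Szego} G. Szeg\H{o}, \emph{Orthogonal polynomials}, 4th ed., Amer. Math. Soc.,
1975.

\bibitem{Zoller} L. Zoller, \emph{New bounds on the toral rank with application to
cohomologically symplectic spaces}, Transform. Groups \textbf{25} (2020), 625--644.

\end{thebibliography}
\end{document}
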